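\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tO}{\widetilde{O}}

\title{Incremental Exact All-Pairs Min-Cut in\\ $\tO(n^{5/2})$ Total Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that maintains exact minimum cuts between \emph{all pairs} of vertices of a simple undirected graph under edge insertions. It handles $m\ge n$ insertions in $\tO(\min\{mn,n^{5/2}\})$ total time. In $O(\log^2 n)$ time it reports the size of a minimum cut between two given vertices, or the side of that cut on which a third vertex lies. For dense graphs the previous bound was $n^{7/2+o(1)}$, by Kenneth-Mordoch and Krauthgamer [STOC 2026]. A bound of $\tO(n^{5/2})$ was known only for one fixed pair, by Goranci and Henzinger [ICALP 2023].

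We also prove that, under the combinatorial 4-clique hypothesis, no combinatorial algorithm supporting these two queries is polynomially faster at any density, even for a single pair. The sparse case of this lower bound answers a question of Saranurak and Wang on partially dynamic maximum flow with unit capacities.
\end{abstract}

\section{Introduction}

The edge connectivity $\lambda(u,v)$ of two vertices is the smallest number of edges whose removal separates them. Gomory and Hu~\cite{GH61} showed that all these values fit into one tree, and such a tree can now be computed in almost-linear time~\cite{ALPS23}. Much less is known when the graph changes. A single new edge can raise the connectivity of a quadratic number of pairs and can move their minimum cuts far away.

We consider the \emph{incremental} version of the problem. A simple, unweighted, undirected graph $G$ on $n$ vertices starts without edges and receives $m\ge n$ of them, one at a time. Among the minimum cuts between $u$ and $v$ there is a unique one whose $u$-side is inclusion-minimal. We call this side the \emph{nearest minimum cut} and denote it by $S(u,v)$. The operations are:
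\begin{itemize}
\item \textsc{Insert}$(x,y)$: add the edge $xy$ to $G$.
\item \textsc{QuerySize}$(u,v)$: report $\lambda(u,v)$.
\item \textsc{QuerySide}$(u,v,x)$: report whether $x\in S(u,v)$.
\end{itemize}
The \emph{total update time} is the time spent on all $m$ insertions. The notation $\tO(\cdot)$ suppresses factors polylogarithmic in $n$.

\paragraph*{Related Work.}
Efficient algorithms for all pairs exist when the connectivity is small. Dinitz and Westbrook~\cite{DW98} maintain the classes of 4-edge-connectivity under insertions, and Jin and Sun~\cite{JS21} handle values up to $(\log n)^{o(1)}$ fully dynamically. Dinitz and Vainshtein~\cite{DV94} maintain the minimum cuts that split one vertex subset. For unrestricted values, Kenneth-Mordoch and Krauthgamer~\cite{KK26} maintain a Gomory--Hu tree of a simple graph, fully dynamically, in $n^{3/2+o(1)}$ time per update. Together with recomputation from scratch, this gives total time $m\cdot\min\{m,n^{3/2}\}\cdot n^{o(1)}$, which is the best bound we know of for maintaining all values under insertions. Static representations of all nearest minimum cuts are studied in~\cite{BKP26}.

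For one fixed pair, incremental augmenting paths take $O(mn)$ total time~\cite{Hen97,GK21}. Goranci and Henzinger~\cite{GH23} obtained $\tO(n^{5/2})$. The global minimum cut is much easier: Goranci, Henzinger and Thorup~\cite{GHT18} maintain it in $\tO(m)$ total time.

On the hardness side, Dahlgaard~\cite{Dah16} showed that one pair in a \emph{directed} simple graph needs $n^{3-o(1)}$ total time under the OMv conjecture. Saranurak and Wang~\cite{SW26} proved an $m^{2-o(1)}$ bound for combinatorial algorithms in capacitated graphs. They asked whether such a bound holds for unit-capacity multigraphs. We know of no earlier superquadratic lower bound for simple undirected graphs.

\paragraph*{Our Results and Technical Overview.}
Our main result (Theorem~\ref{thm:main}) is a Monte Carlo algorithm with total update time $\tO(n\cdot\min\{m,n^{3/2}\})$ and query time $O(\log^2 n)$. It improves the previous bound by a factor of about $m/n$, and it handles all pairs within the best time known for one pair. It works against an adversary who sees the answers. It does not keep an explicit Gomory--Hu tree.

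We treat each range $[w,2w)$ of cut values separately. Random edges tie vertices to $O(n/w)$ \emph{hubs}. This is an online form of star contraction~\cite{AEG22}, one of the contraction schemes for simple graphs that followed~\cite{KT19,GNT20}. A minimum $(u,v)$-cut survives with constant probability unless most edges of $u$ or of $v$ cross it. In that case it is an \emph{isolating cut}~\cite{LP20,AKT21}, which separates one terminal from all other terminals of a suitable set. Pairing a contraction for one range of values with a separate structure for trivial cuts is a technique of~\cite{GHT18} for the global minimum cut. The distinction between the two kinds of $(u,v)$-cuts appears in~\cite{AKT22,KK26}.

The pairwise connectivities can grow on $\Theta(n^2)$ different insertions, and one search for an augmenting path costs $\tO(n^{3/2})$. Our contribution is to show that $\tO(n)$ searches suffice. Among $p$ hubs, $O(p)$ searches per connectivity value maintain all nearest minimum cuts (Lemma~\ref{lem:watches}). For isolating cuts, almost all augmenting paths can be chosen to have at most two edges, and the others can be charged to neighbors of the terminals (Lemmas~\ref{lem:isolating} and~\ref{lem:sum}). Section~\ref{sec:monitors} shows how to keep all these searches up to date without passing every edge to every search.

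Our second result (Theorem~\ref{thm:lower}) is a matching lower bound of $\min\{mn,n^{5/2}\}^{1-o(1)}$ under the combinatorial 4-clique hypothesis. This determines the complexity of the problem for combinatorial algorithms. For $m=\Theta(n)$ the proof uses only \textsc{QuerySize}, which answers the question of~\cite{SW26}. For larger $m$ it also uses \textsc{QuerySide}. We leave open whether the values alone can be maintained faster, and whether fast matrix multiplication helps.

\section{Preliminary}\label{sec:prelim}

Throughout, $M=\min\{m,n^{3/2}\}$, so $n\le M$ and $m\le nM$. The following notions apply to any multigraph, which we name in a subscript when necessary.

A \emph{cut} is a vertex set $S$, and its \emph{size} $d(S)$ is the number of edges with exactly one end in $S$. An \emph{$(A,B)$-cut} contains $A$ and is disjoint from $B$. Its minimum size is $\lambda(A,B)$. By submodularity, one minimum $(A,B)$-cut is contained in all others; we denote it by $S(A,B)$. We identify a vertex with its singleton set. The relation $\lambda(a,b)\ge k$ is an equivalence, and we call its classes \emph{$k$-classes}. A cut of size less than $k$ splits no $k$-class.

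\begin{fact}\label{fact:nearest}
Let $\lambda(a,b)=\lambda(a',b')=k$, with $a$ and $a'$ in the same $(k+1)$-class. If a cut of size $k$ contains $a$ and avoids both $b$ and $b'$, then $S(a,b)=S(a',b')$. In particular, this holds if $b'\notin S(a,b)$.
\end{fact}
\begin{proof}
The given cut contains $a'$, so it contains $S(a,b)$ and $S(a',b')$. Each of these two sets therefore has size $k$, contains $a$ and $a'$, and avoids $b$ and $b'$. So each contains the other.
\end{proof}

\begin{fact}[\cite{GH61}]\label{fact:gh}
For every vertex set $Q$ there is a tree on $Q$ such that, for each tree edge $ab$, some minimum $(a,b)$-cut partitions $Q$ in the same way as the removal of $ab$ from the tree.
\end{fact}

A \emph{$k$-flow} from $v$ to $B$ is a set of oriented edges, called \emph{used}, that decomposes into $k$ paths from $v$ to $B$ and possibly some cycles. A depth-first search removes the cycles in linear time. The \emph{residual graph} contains each unused edge in both directions and each used edge against its orientation. The flow is maximum if and only if $v$ cannot reach $B$ in the residual graph. In that case $S(v,B)$ is the set of vertices that $v$ reaches, and $S(B,v)$ is the set of vertices that reach $B$.

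We need two known properties of flows. Their short proofs are in the appendix.

\begin{lemma}[cf.~\cite{KL98}]\label{lem:short}
Let $H$ consist of a simple graph with $n$ vertices and at most $m$ edges, together with extra edges that each touch a fixed set of $p$ vertices. An acyclic $k$-flow in $H$ uses at most $\min\{m,2n\sqrt k\}+2pk$ edges.
\end{lemma}

\begin{lemma}[cf.~\cite{CHR03}]\label{lem:compose}
From acyclic $k$-flows from $a$ to $b$ and from $b$ to $c\ne a$, one can compute an acyclic $k$-flow from $a$ to $c$ in time linear in $n$ and their sizes.
\end{lemma}

\section{Residual monitors}\label{sec:monitors}

Let $H$ be a multigraph on $n$ vertices that undergoes edge insertions.

\begin{definition}
A \emph{monitor} is created from a flow $f$ in the current graph, a set of \emph{seeds}, and possibly one \emph{ignored} vertex $v$. Its \emph{network} is the residual graph of $f$ at the time of creation, plus both directions of every later edge not incident with $v$. Its \emph{set} consists of the vertices reachable from the seeds in this network. New seeds may be added, and the monitor may be destroyed.
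\end{definition}

\begin{lemma}\label{lem:monitors}
Suppose that $H$ receives $U$ edges and that $P$ monitors are created, where $U,P\le n^{O(1)}$. Suppose that each flow has $O(M)$ edges and that each vertex is ignored by $O(1)$ monitors at a time. Then all monitors can be maintained deterministically in $\tO(U+PM)$ total time. Each monitor tests membership in its set in $O(1)$ time and reports vertices as they enter it. At creation it also provides a residual search tree from the seeds.
\end{lemma}
\begin{proof}
\emph{Old edges.} We keep a spanning forest of $H$ with the algorithm of~\cite{HLT01}, which takes $O(\log^2 n)$ amortized time per insertion or deletion. To create a monitor, we delete the used edges, copy the spanning forest, and reinsert them. The copied forest and the reversed used edges form a \emph{snapshot}. It has $O(M)$ arcs and the same reachability relation as the residual graph. We search it from the seeds.

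\emph{Later edges.} Divide the insertion sequence into dyadic blocks. When a block is complete, we compute a standard certificate for it. Discard parallel copies, take a depth-first forest, and add for each vertex its back edge to the highest ancestor, if it has a back edge. All certificates together take $\tO(U)$ time. Any vertex set $Y$ spans at most $2|Y|$ edges of a certificate.

For every $v$, the block and its certificate have the same components after $v$ is deleted. To see this, let $xy$ be a back edge from $x$ to its ancestor $y$, with $x,y\ne v$. If the tree path from $x$ to $y$ avoids $v$, we use it. Otherwise we take the stored back edge of $x$, which leads to $y$ or above, and descend to $y$.

The edges inserted after the creation of a monitor form $O(\log n)$ complete blocks. When a new edge or seed adds a vertex to its set, we continue the search from there. At each added vertex $y$ we scan the snapshot arcs out of $y$. If $y\neq v$, we also scan the edges at $y$ in the certificates of these blocks, skipping $yv$.

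Let $Y$ be the set of vertices added in one operation. Before the operation, no later edge avoiding $v$ crossed the boundary of the monitor's set. So every scanned certificate edge has both ends in $Y$, except for the new edge and the edges to $v$. Scanning certificates thus costs $\tO(|Y|)$. Each snapshot arc is scanned once, so a monitor costs $\tO(M)$ over its lifetime.

\emph{Finding the affected monitors.} Let $I(x)$ be the set of live monitors whose set contains $x$. A new edge $xy$ affects only monitors in the symmetric difference of $I(x)$ and $I(y)$. Store each $I(x)$ as a binary trie of depth $O(\log n)$ over the monitor numbers. Identical subtries are stored only once, using a dictionary keyed by height and child pointers. Changing one element costs $O(\log^2 n)$. We list the symmetric difference in $O(\log n)$ time per element by descending both tries and skipping equal pointers. All but $O(1)$ of the listed monitors gain a vertex, which pays for listing them.
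\end{proof}

\section{Incremental Exact All-Pairs Minimum Cut}\label{sec:main}

Fix a power of two $w\le n$, called the \emph{scale}. We describe two deterministic data structures and then connect them by a random contraction.

\paragraph*{Maintaining cuts between hubs.}
Let $X$ be a fixed set of $p=O(n/w)$ vertices, called \emph{hubs}. Let $H$ be an incremental multigraph that consists of $G$ and extra edges incident with hubs. In this part, cuts and flows refer to $H$, and classes are restricted to $X$. By Lemma~\ref{lem:short}, an acyclic flow of value at most $2w$ has $O(M)$ edges.

We store a table of the values $\min\{\lambda(a,b),2w\}$ for $a,b\in X$. For each $k\le 2w$ we store the $k$-classes, a root for each class, and an acyclic $k$-flow from each hub to its root. Lemma~\ref{lem:compose} then yields a $k$-flow between any two hubs of one $k$-class in $O(M)$ time.

Let $\lambda(a,b)=k<2w$. A \emph{watch $(a,b)$ of level $k$} is a monitor created from a $k$-flow from $a$ to $b$, with seed $a$ and no ignored vertex. We call $a$ its \emph{source}, and we destroy the watch when its set reaches $b$. While it is live, $\lambda(a,b)=k$ and its set is $S(a,b)$.

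For each $(k+1)$-class $D$ and hub $b$, a list $L_k(D,b)$ holds the live watches of level $k$ whose source is in $D$ and whose set avoids $b$. The \emph{list of a pair} $(a,b)$ with $\lambda(a,b)=k$ is $L_k(D,b)$, where $D$ is the $(k+1)$-class of $a$. By Fact~\ref{fact:nearest}, every watch in this list has the set $S(a,b)$. We keep the following invariant:
\begin{center}
\emph{every ordered pair of hubs with $\lambda(a,b)<2w$ has a nonempty list.}
\end{center}
An insertion is processed in three steps.
\begin{enumerate}
\item Update the watches and the lists. Call a pair \emph{lost} if its list became empty. For each list $L_k(D,b)$ that became empty, record the pair $(a,b)$, where $a$ is the root of $D$, provided its table entry is $k$.
\item Determine the recorded pairs $(a,b)$ for which $(b,a)$ is also lost. For each of them, with old value $k$, merge the $(k+1)$-classes of $a$ and $b$ unless they are already merged. To do so, compute a $k$-flow between the two roots, augment it once using a temporary monitor, and remove its cycles. Give the hubs of the smaller class new flows by Lemma~\ref{lem:compose}, and concatenate the lists of the two classes. Increase the table entries of all ordered pairs across the two classes, and record these pairs.
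\item Go through the recorded pairs. If a pair has value less than $2w$ and its list is empty, create a watch for it and enter the watch in the lists.
\end{enumerate}
Initially, Step 3 is run on all ordered pairs.

\begin{lemma}\label{lem:lost}
An insertion increases a value $\lambda(a,b)=k<2w$ if and only if both $(a,b)$ and $(b,a)$ are lost.
\end{lemma}
\begin{proof}
A watch that stays in one of the two lists still provides a cut of size $k$ between $a$ and $b$. Conversely, if both pairs are lost, the new edge crosses both of the old sets $S(a,b)$ and $S(b,a)$. These sets are disjoint, so the edge joins them. Every old minimum $(a,b)$-cut contains the first set and avoids the second, so its size increases.
\end{proof}

Hence Step 2 produces the correct classes, and Step 3 restores the invariant. The next lemma bounds the work.

\begin{lemma}\label{lem:watches}
For each $k<2w$, at most $2(p-1)$ watches of level $k$ are ever created.
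\end{lemma}
\begin{proof}
In this proof, watches have level $k$ and ``class'' means $(k+1)$-class. Extend the insertion sequence until all hubs form one class, so that every watch dies.

We mark each watch when it is created. Suppose an insertion merges $j\ge2$ classes $D_1,\dots,D_j$ into one. Choose $q_i\in D_i$ and let $Q=\{q_1,\dots,q_j\}$. Just before the insertion, any two vertices of $Q$ have connectivity exactly $k$. At that moment we unmark every watch whose source lies in some $D_i$ and whose set does not contain all of $Q$. A watch $(a,b)$ dies only when the classes of $a$ and $b$ merge, and its set avoids the class of $b$. So every watch is unmarked by the time it dies.

We claim that \emph{marked watches with sources in the same class have different sets}. A watch is created only when the list of its pair is empty, so its set differs from the others at that time. Cut sizes never decrease. So if two watches have the same set after an insertion, that set also had size $k$ before it. If their sources were already in one class, Fact~\ref{fact:nearest} shows that their sets were already equal.

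It remains to consider watches $(a,b)$ and $(a',b')$ that stay marked while the classes of $a$ and $a'$ merge. Let $R$ and $R'$ be their sets before the insertion. Both contain $Q$, and therefore both contain $a$ and $a'$. Suppose the watches have a common set $Z$ afterwards. The rest of this paragraph refers to the graph before the insertion. There $d(Z)=k$, so $R'\subseteq Z$ and $b\notin R'$. As $\lambda(a',b)\ge\min\{\lambda(a',a),\lambda(a,b)\}=k$, Fact~\ref{fact:nearest} gives $R'=S(a',b)$. Take an $(a,a')$-cut $Y$ of size $k$. If $b\notin Y$, then $R=S(a,b)\subseteq Y$, contradicting $a'\in R$. If $b\in Y$, then $R'=S(a',b)\subseteq V\setminus Y$, contradicting $a\in R'$. This proves the claim.

Now count the watches unmarked at one merge. By Fact~\ref{fact:nearest}, such a watch with source in $D_i$ has the set $S(q_i,q)$ for some $q\in Q$. Let $T$ be the tree of Fact~\ref{fact:gh} for $Q$. If $q$ and $q'$ lie in the same component of $T-q_i$, then a cut of size $k$ contains $q_i$ and avoids both, so $S(q_i,q)=S(q_i,q')$. By the claim, at most $\deg_T(q_i)$ watches with source in $D_i$ are unmarked. The merge therefore unmarks at most $2(j-1)$ watches, and the numbers $j-1$ sum to $p-1$ over all merges.
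\end{proof}

\begin{lemma}\label{lem:hubs}
If $H$ receives $U$ edges, the hub structure takes $\tO(U+nM)$ total time. For hubs $a\ne b$ it returns $\min\{\lambda(a,b),2w\}$ in $O(1)$ time. If $\lambda(a,b)<2w$, it also tests membership in $S(a,b)$ in $O(1)$ time.
\end{lemma}
\begin{proof}
Each level has $O(p)$ watches and merges, and hence $O(p)$ monitors. It has $O(p\log p)$ applications of Lemma~\ref{lem:compose}, since a hub receives a new flow only when its class doubles. It has $O(p^2)$ list operations, table changes and recorded pairs. Summing over the $O(w)$ levels and using $pw=O(n)$, Lemma~\ref{lem:monitors} gives the bound. A membership query uses the first watch in the list of $(a,b)$.
\end{proof}

\paragraph*{Maintaining isolating cuts.}
We now work in the simple graph $G$, with a set $K$ of \emph{terminals} that grows one vertex at a time. Let $N(K)$ be the set of vertices with a neighbor in $K$. For each $v\in K$ we keep a maximum flow $f_v$ from $v$ to $K-v$.

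A neighbor $x$ of $v$ is \emph{easy} if $x\in K$, or if at least two edges between $x$ and $K-v$ are unused by $f_v$. A \emph{short step} at an easy neighbor $x$ adds the edge $vx$ to $f_v$. If $x\notin K$, it also adds one of those unused edges. Note that the other one stays unused.

The procedure \textsc{Rebuild}$(v)$ first destroys the monitors of $v$. It then removes the cycles of $f_v$ and creates a \emph{forward} monitor from $f_v$ with seed $v$. If this monitor reaches $K-v$, the procedure augments $f_v$ along a residual path \emph{that stops at its first vertex in $K-v$}, and starts over. Otherwise it creates a \emph{backward} monitor from the reversal of $f_v$, with seeds $K-v$. Both monitors ignore $v$. The update rules are as follows.
\begin{itemize}
\item When $v$ joins $K$, start with an empty flow $f_v$, take a short step at every easy neighbor, and call \textsc{Rebuild}$(v)$. Add $v$ as a seed to the backward monitors of the other terminals.
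\item When an edge $vx$ is inserted with $v\in K$, take a short step if $x$ is easy, and call \textsc{Rebuild}$(v)$ otherwise. If $x\in K$, do the same for $x$.
\item Whenever the forward set of a terminal $v$ meets $K-v$, call \textsc{Rebuild}$(v)$.
\end{itemize}

\begin{lemma}\label{lem:isocorrect}
After each update, $f_v$ is maximum, and the forward and backward sets of $v$ are $S(v,K-v)$ and $S(K-v,v)$. A rebuild caused by the third rule augments at least once.
\end{lemma}
\begin{proof}
Since the last rebuild, $f_v$ has changed only by short steps. So the true residual graph differs from the network of the forward monitor in two ways. It has additional arcs into $v$. It also lacks one arc from $x$ to $K-v$ for each short step at a vertex $x$ that was outside $K$ at the time. Each such $x$ still has another arc to $K-v$ in both graphs.

It follows that $v$ reaches $K-v$ in one graph exactly when it does in the other. If it does not, then it reaches no such $x$, and it reaches the same vertices in both graphs. In that case arcs into $v$ are of no use for reaching $K-v$, so the same vertices reach $K-v$ in both graphs. Finally, the network of the backward monitor is the reversal of the network of the forward monitor.
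\end{proof}

\begin{lemma}\label{lem:isolating}
The isolating structure takes $\tO((|K|+|N(K)|)\,M)$ time, where both sets are taken at the end. This excludes the $\tO(m)$ term of Lemma~\ref{lem:monitors}, which structures with disjoint terminal sets can share.
\end{lemma}
\begin{proof}
Each edge $vx$ is examined once for $v$. Call it \emph{hard for $v$} if $x$ is not easy at that time; then $x\notin K$ at that time. Let $b_v$ be the number of these edges, and let $a_v$ be the number of augmentations in all calls of \textsc{Rebuild}$(v)$. If $v$ takes $s_v$ short steps, then $f_v$ has value $s_v+a_v$ and $\deg(v)=s_v+b_v$. Hence $a_v\le b_v$.

Call an edge $rx$ \emph{late at $x$} if $r$ was a terminal when it was inserted. A hard edge $vx$ is of one of three types.
\begin{enumerate}
\item[(i)] It was present when $v$ joined. Then no edge between $x$ and $K-v$ was used, so $x$ had at most one neighbor in $K-v$. For each $x$, this happens for at most two terminals $v$.
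\item[(ii)] It is one of the first three late edges at $x$.
\item[(iii)] It is late at $x$, and at least three late edges at $x$ precede it. Since $G$ is simple, these join $x$ to $K-v$. Since $x$ is not easy, $f_v$ uses at least two of them.
\end{enumerate}
Consider a used late edge $rx$ in case (iii). The vertex $r$ has been a terminal at all times when both this edge and $f_v$ existed. Augmenting paths stop at the first terminal, and $v$ has taken no short step at $x$. So the edge became used as the last edge of an augmenting path, traversed from $x$ to $r$. Thus each edge $vx$ of type (iii) accounts for two augmenting paths of $v$ whose penultimate vertex is $x$. Therefore $v$ has at most $a_v/2\le b_v/2$ edges of type (iii). Types (i) and (ii) occur at most $5|N(K)|$ times in total, and we obtain
\[
\sum_{v\in K} a_v\le\sum_{v\in K} b_v\le 10\,|N(K)|.
\]

By Lemma~\ref{lem:isocorrect}, terminal $v$ creates $O(1+a_v+b_v)$ monitors. By Lemma~\ref{lem:short}, each is created from a flow with $O(M)$ edges. To test whether $x\notin K$ is easy, we scan a stored list of its neighbors in $K$ until two unused edges are found. At that time $f_v$ uses at most $2a_v$ edges at $x$, so all tests for $v$ cost $\tO(n(1+a_v))$. Keeping the neighbor lists and adding seeds costs $\tO(n)$ per terminal. The bound follows from Lemma~\ref{lem:monitors}.
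\end{proof}

\paragraph*{Contracting towards the hubs.}
For each scale $w$ we run $\Theta(\log n)$ independent \emph{copies} of Algorithm~\ref{alg:copy}. In place of contracting an edge, a copy adds a \emph{bundle} of $2w$ parallel edges, which no cut of size less than $2w$ can cross. We also keep the connected components of $G$ by union-find.

\begin{algorithm}[ht]
\caption{\textsc{One Copy at Scale $w$}}\label{alg:copy}
\textbf{Initialization.} Make each vertex a hub independently with probability $1/w$. If there are more than $100n/w$ hubs, discard the copy. Toss a fair coin for each ordered pair of vertices. Start the hub structure on an empty multigraph $H$. For each $w$-class $D$ of hubs, start an isolating structure in $G$. Its terminal set, called a \emph{group}, will be
\[K_D=\{v : v\text{ is attached and }h(v)\in D\}.\]
\textbf{Insertion of an edge $e$.}
\begin{enumerate}
\item Insert $e$ into $H$. For each of the two orderings $(v,x)$ of its ends, check whether $v$ is unattached, $x$ is a hub, and the coin of $(v,x)$ shows heads. If so, \emph{attach} $v$: set $h(v)=x$ and insert a bundle between $v$ and $x$ into $H$.
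\item For each $w$-class formed by merging in Step 1, keep the isolating structure of the old class with the most hubs, and destroy those of the other old classes.
\item Pass $e$ to the monitors on $G$ and to the remaining structures that have an end of $e$ as a terminal.
\item Let the newly attached vertices, and the terminals of destroyed structures, join their groups one at a time.
\end{enumerate}
\end{algorithm}

Consider a query about $u\ne v$. If they lie in different components, then $\lambda(u,v)=0$ and $S(u,v)$ is the component of $u$. Otherwise, every copy in which both are attached offers the following \emph{candidates}, along with their sizes:
\begin{enumerate}
\item[(a)] $S_H(h(u),h(v))$, if $h(u)\neq h(v)$ and $\lambda_H(h(u),h(v))<2w$;
\item[(b)] $S_G(u,K-u)$ and $S_G(K-v,v)$, if $u$ and $v$ belong to the same group $K$.
\end{enumerate}
\textsc{QuerySize} returns the smallest size of a candidate. \textsc{QuerySide} returns yes if $x$ lies in every candidate of that size.

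\paragraph*{Correctness.}
Every candidate is a $(u,v)$-cut of $G$ with the stated size. This is immediate for (b). The cut in (a) crosses no bundle, so it contains $u$, avoids $v$, and has the same size in $G$ as in $H$. Since $S_G(u,v)$ is contained in all minimum $(u,v)$-cuts, both queries are answered correctly whenever $S_G(u,v)$ is a candidate.

\begin{lemma}\label{lem:success}
Fix the insertion sequence, a time, and a pair with $w\le\lambda_G(u,v)<2w$. A copy at scale $w$ offers $S=S_G(u,v)$ with probability $\Omega(1)$.
\end{lemma}
\begin{proof}
Write $\lambda=\lambda_G(u,v)$. Call $z\in\{u,v\}$ \emph{exposed} if it has fewer than $w/2$ neighbors on its own side of $S$. We first choose a set $W$ such that $d_G(W)<2w$ and each of $u,v$ has at least $w/2$ neighbors on its own side of $W$.

If neither vertex is exposed, let $W=S$. Otherwise let $z$ be exposed, let $T\in\{S,V\setminus S\}$ be its side, and let $W=T-z$. Let $\alpha<w/2$ count the edges between $z$ and $W$, and let $\beta$ count the edges between $W$ and $V\setminus T$. Then $\deg(z)-\alpha+\beta=\lambda\le\deg(z)$, so $\beta\le\alpha$ and $d_G(W)=\alpha+\beta<w$. Both $u$ and $v$ lie outside $W$, have degree at least $w$, and have at most $\alpha$ neighbors in $W$. So $W$ is as required.

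Each of $u,v$ has a hub neighbor on its own side of $W$ with probability at least $1-e^{-1/2}$. These events are increasing in the hub set, so by Harris's inequality both occur with probability more than $0.15$. Let $Z$ count the ordered pairs $(y,x)$ such that $yx$ is an edge crossing $W$ and $x$ is a hub. Then $\mathbb{E}[Z]<4$. By Markov's inequality, $Z>40$ with probability at most $0.1$, and the copy is discarded with probability at most $0.01$. So with probability at least $0.04$ both hub neighbors exist, $Z\le40$, and the copy is kept. Given such a hub set, with probability at least $2^{-42}$ the $Z$ coins show tails and the coins from $u$ and $v$ to their hub neighbors show heads. Then $u$ and $v$ are attached, and no bundle crosses $W$. Assume this from now on.

If neither vertex is exposed, $S$ is an $(h(u),h(v))$-cut of size $\lambda<2w$ in $H$. So candidate (a) exists and has size at most $\lambda$. It is a $(u,v)$-cut of $G$, so its size is exactly $\lambda$ and it contains $S$. It is also contained in $S$, because $S$ is then a minimum $(h(u),h(v))$-cut of $H$.

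Now let $z$ be exposed. Since $\lambda_H(u,v)\ge w$ and bundles have $2w$ edges, $u$ and $v$ lie in the same group $K$, and $K$ lies in one $w$-class of $H$. As $d_H(W)<w$ and $u\notin W$, the set $W$ contains no vertex of $K$. Hence $T\cap K=\{z\}$. If $z=u$, then $S$ is a $(u,K-u)$-cut. If $z=v$, then $S$ is a $(K-v,v)$-cut. All cuts of either kind are $(u,v)$-cuts, so $S$ is the nearest minimum cut of its kind. It is therefore one of the candidates (b).
\end{proof}

\paragraph*{Running Time Analysis.}
Neighborhoods of different groups can overlap heavily, so Lemma~\ref{lem:isolating} alone does not bound the total cost. The next lemma uses the fact that a large overlap forces classes to merge.

\begin{lemma}\label{lem:sum}
In one copy, the sum of $|K|+|N(K)|$ over all isolating structures ever used is $O(n\log n)$. Here each structure is measured after the last insertion that it survives.
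\end{lemma}
\begin{proof}
Associate with each structure the time of its measurement and its class of hubs at that time. These classes form a laminar family. If a structure with class $D$ is destroyed, every later class containing $D$ has at least $2|D|$ hubs. So the structures with a given value of $\lfloor\log_2|D|\rfloor$ have pairwise disjoint classes. It suffices to bound the sum over these structures by $O(n)$.

Number them $1,\dots,q$ so that their times satisfy $t_1\le\dots\le t_q$. Their groups $K_1,\dots,K_q$ are disjoint, so $\sum_i|K_i|\le n$. Also $q\le100n/w$. From time $t_i$ on, $K_i$ lies within one $w$-class of $H$. At time $t_i$, that class contains no vertex of $K_j$ for $j<i$.

Build a multigraph of \emph{links} on $\{1,\dots,q\}$. For each vertex $x$, list the indices $i$ with $x\in N(K_i)$ at time $t_i$ in increasing order, and link consecutive ones. For each such $i$, fix one edge between $x$ and $K_i$ that is present at time $t_i$. A link between $j<i$ then corresponds to a two-edge walk from $K_j$ to $K_i$ that exists at time $t_i$. An edge of $G$ is fixed at most once for each of its ends, so it lies on at most four of these walks.

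Suppose there are more than $4wq$ links. Then the link graph has a $4w$-edge-connected subgraph with at least two nodes. Indeed, otherwise we could split it into single nodes by $q-1$ successive cuts of fewer than $4w$ links each. Let $i$ be the largest node of this subgraph and let $j$ be another node of it. At time $t_i$, some cut of $H$ of size less than $w$ separates $K_i$ from $K_j$, and it splits none of $K_1,\dots,K_i$. At least $4w$ links of the subgraph join groups on opposite sides of this cut. Their walks contain at least $w$ distinct crossing edges, a contradiction.

Hence $\sum_i|N(K_i)|\le n+4wq=O(n)$.
\end{proof}

\begin{theorem}\label{thm:main}
There is a Monte Carlo algorithm that processes $m\ge n$ edge insertions into an initially empty simple graph on $n$ vertices in $\tO(\min\{mn,n^{5/2}\})$ total time. It answers \textsc{QuerySize} and \textsc{QuerySide} for any pair of vertices in $O(\log^2 n)$ time. With high probability all answers are correct, even if the operations depend on earlier answers.
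\end{theorem}
\begin{proof}
In one copy, $H$ receives at most $m+2wn=O(nM)$ edges, so the hub structure costs $\tO(nM)$ by Lemma~\ref{lem:hubs}. The isolating structures that exist at any one time have disjoint groups and share one system of monitors on $G$. By Lemmas~\ref{lem:isolating} and~\ref{lem:sum}, they cost $\tO(m+nM)=\tO(nM)$ in total. There are $O(\log^2 n)$ copies, and a query spends $O(1)$ time in each.

For a fixed insertion sequence there are at most $n^4$ choices of a time and a pair. By Lemma~\ref{lem:success} and a union bound, $C\log n$ copies per scale make all possible answers correct with high probability, for a large enough constant $C$. For an adaptive adversary, fix its random choices and consider the sequence it produces when all answers are correct. Correct answers are unique, so this sequence is independent of our random choices. With high probability the algorithm is correct on it, and then it is the sequence that actually occurs.
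\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}

The \emph{combinatorial 4-clique hypothesis} states that, for every $\varepsilon>0$, no combinatorial algorithm detects a 4-clique in a $\nu$-vertex graph in $O(\nu^{4-\varepsilon})$ time, even with randomization. As usual, ``combinatorial'' excludes fast matrix multiplication. The algorithm of Section~\ref{sec:main} is combinatorial.

The reduction uses three known devices: switching vertices on and off to encode cliques (see, e.g.,~\cite{JX22}), undoing an insertion by further insertions~\cite{Dah16,SW26}, and replacing an arc by three undirected edges~\cite{Mad11}. The additional step is to place many instances in series. They then share one flow, and so they fit into a small simple graph.

\begin{lemma}\label{lem:reduction}
Let $L\le N$. Suppose we are given $L$ four-partite graphs, each with $N$ vertices per part. We can decide whether one of them has a 4-clique using $\Theta(LN^2)$ insertions into a simple graph with $\Theta(N^2)$ vertices, $O(LN^2)$ queries about one pair $(s,t)$, and $O(LN^2)$ further time. The operations do not depend on the answers. If $L=1$, only \textsc{QuerySize} is used.
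\end{lemma}
\begin{proof}
We first build a multigraph with \emph{junctions} $h_0,\dots,h_L$ and one gadget between $h_{i-1}$ and $h_i$ for each instance $i$.

\emph{The gadget.} Let instance $i$ have parts $A,B,C,D$. Define a digraph $\Delta_i$ with vertices $b,b'$ for $b\in B$ and $x^-,x^+$ for $x\in C\cup D$. It has all the arcs $(x^-,x^+)$. It also has the arcs $(b,c^-)$, $(c^+,d^-)$ and $(d^+,b')$ for the edges $bc$, $cd$ and $db$ of the instance, where $b\in B$, $c\in C$ and $d\in D$.

For each arc $(x,y)$, insert the edges $xy$, $h_{i-1}y$ and $xh_i$. If $T$ contains $h_{i-1}$ and avoids $h_i$, these edges contribute $1+2[x\in T,\,y\notin T]$ to $d(T)$.

To make a \emph{request} $(x,y)$, insert two edges $h_{i-1}x$ and two edges $yh_i$. They contribute $2-2([x\in T]-[y\in T])$. To \emph{withdraw} the request, insert the four edges for $(y,x)$. The total contribution is then the constant $4$. Thus the gadget contributes
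\[
 c_i+2\Bigl(\mathrm{out}_{\Delta_i}(T)-\sum_{\text{pending }(x,y)}\bigl([x\in T]-[y\in T]\bigr)\Bigr).
\]
Here $\mathrm{out}_{\Delta_i}(T)$ counts the arcs leaving $T$. The \emph{offset} $c_i$ is the number of arcs, plus twice the number of requests and withdrawals, plus the number of direct edges $h_{i-1}h_i$.

Call the minimum of this expression over $T$ the \emph{value} of the gadget. Give each pending request $(x,y)$ a unit supply at $x$ and a unit demand at $y$, and give the arcs of $\Delta_i$ unit capacities. By the max-flow min-cut theorem, the value equals $c_i$ minus twice the amount of supply that cannot be routed.

\emph{The operations.} Number the vertices of $A$ and of $B$ from $1$ to $N$ in every instance. For each $a$, in every gadget, request $(x^-,x^+)$ for all $x\in C\cup D$ that are not adjacent to $a$. Then run one \emph{round} for each $b$, and afterwards withdraw these requests. Using direct edges, we keep the offsets equal between rounds, as if every gadget had $3N^2+2N$ arcs and $2N$ such requests for each $a$. The offsets never exceed $15N^2+2N\le17N^2$.

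A round begins by requesting $(b,b')$ in every gadget. Let $c$ be the common offset after this. The requests $(x^-,x^+)$ alone can be routed on their own arcs. Moreover, that arc is the only arc out of $x^-$ and the only arc into $x^+$. So all supplies can be routed exactly when $\Delta_i$ has a path from $b$ to $b'$ that avoids the requested arcs. Equivalently, $b$ forms a triangle with two neighbors of $a$, one in $C$ and one in $D$. The gadget has value $c$ if so, and value $c-2$ otherwise. If $a$ and $b$ are adjacent, such a triangle is the same as a 4-clique through $a$ and $b$.

Join $s$ to $h_0$, and $h_L$ to $t$, by $20N^2$ paths of length two each. Then $\lambda(s,t)$ is the smallest value of a gadget. For $i=1,\dots,L$ in turn, we read the value of gadget $i$ and then withdraw its request $(b,b')$, which raises its value to $c+2$. When we read gadget $i$, all earlier gadgets have value $c+2$ and no gadget has value below $c-2$. So gadget $i$ has value $c-2$ if and only if
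\[
\lambda(s,t)=c-2\quad\text{and}\quad h_i\notin S(s,t).
\]
For $L=1$ the first condition suffices.

\emph{Making the graph simple.} Replace each junction by a clique on $50N$ vertices. A vertex of $\Delta_i$ has at most $3N$ edges to each junction, and we send them to distinct clique vertices. The at most $17N^2$ direct edges between two junctions become distinct edges between fixed subsets of $5N$ vertices of the two cliques. The paths from $s$ and $t$ are spread so that each vertex of an end clique receives at most $N$ of them.

Each gadget has $6N$ vertices, so a clique vertex has at most $22N$ edges leaving its clique. Suppose a cut splits a clique, with $j\le25N$ vertices in the smaller part. Moving that part to the other side removes at least $25Nj$ edges from the cut and adds at most $22Nj$. Hence no minimum $(s,t)$-cut splits a clique, and the analysis above still applies, with any vertex of its clique standing for $h_i$. The graph has $\Theta(N^2+LN)=\Theta(N^2)$ vertices and $\Theta(LN^2)$ edges.
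\end{proof}

\begin{theorem}\label{thm:lower}
Fix $\gamma\in[1,3/2]$ and $\varepsilon>0$, and assume the combinatorial 4-clique hypothesis. No combinatorial algorithm processes $m=\Theta(n^\gamma)$ insertions into a simple undirected graph, together with $O(m)$ queries about one fixed pair, in $O((mn)^{1-\varepsilon})$ total time. For $\gamma=1$ this holds with \textsc{QuerySize} alone, and it also holds for deletions in place of insertions, with preprocessing counted in the total time.
\end{theorem}
\begin{proof}
Given a graph on $\nu$ vertices, let $g=\lfloor\nu^{(\gamma-1)/(\gamma+1)}\rfloor$ and $N=\lceil\nu/g\rceil$. Split the vertices into $g$ blocks, each padded to size $N$ with isolated vertices. Every ordered 4-tuple of blocks defines a four-partite instance. The graph has a 4-clique exactly when one of these $L=g^4$ instances does.

We have $L\le\nu^{4/5}\le N$ and $L=\Theta(N^{2\gamma-2})$. Lemma~\ref{lem:reduction} therefore gives $n=\Theta(N^2)$, $m=\Theta(n^\gamma)$ and $mn=\Theta(LN^4)=\Theta(\nu^4)$. The assumed algorithm would detect a 4-clique in $O(\nu^{4-4\varepsilon}+\nu^{12/5})$ time, contradicting the hypothesis. For $\gamma=1$ we have $L=1$. The operations are fixed in advance, so they can also be run backwards as deletions.
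\end{proof}

For $m$ larger than $n^{3/2}$, adding a separate component to the instance for $\gamma=3/2$ gives a lower bound of $n^{5/2-o(1)}$. Thus Theorem~\ref{thm:main} is tight at every density. The case $\gamma=1$ gives an $m^{2-o(1)}$ bound for the value of a maximum flow in simple undirected graphs, and hence in the unit-capacity multigraphs of~\cite{SW26}.

\appendix
\section{Missing proofs in Section~\ref{sec:prelim}}

\begin{proof}[Proof of Lemma~\ref{lem:short}]
The flow is a union of $k$ simple paths, and each of them has at most $2p$ extra edges. Number the vertices in a topological order of the flow, and let the \emph{span} of an edge be the difference between the numbers of its ends. The spans along one path sum to less than $n$. So at most $n\sqrt k$ used edges have span greater than $\sqrt k$. The simple graph has at most $n\sqrt k$ edges of span at most $\sqrt k$, and at most $m$ edges in all.
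\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compose}]
Decompose the flows into paths $P_1,\dots,P_k$ from $a$ to $b$ and $Q_1,\dots,Q_k$ from $b$ to $c$. We run a stable matching procedure, moving one token along each $P_i$ from $a$.

Suppose a token is about to traverse an edge $e$ that lies on some $Q_j$. If $Q_j$ holds no token, or holds one at an earlier edge of $Q_j$, then the arriving token stops in front of $e$ and $Q_j$ holds it. The previously held token, if any, traverses its edge and moves on. In all other cases the arriving token traverses $e$. After linear time, every token is either held or has finished its path at $b$.

The edge at which $Q_j$ holds a token only moves towards $c$. So every traversed edge of $Q_j$ strictly precedes its final holding edge. A path $Q_j$ that holds no token has no traversed edge, and the number of such paths equals the number of finished tokens.

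Extend the route of each held token along the path that holds it, starting from the end of the holding edge where the token stands. Extend the route of each finished token by a different path $Q_j$ that holds no token. No extension contains a traversed edge, so we obtain $k$ edge-disjoint trails from $a$ to $c$. Finally, remove the cycles.
\end{proof}

\end{document}
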